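# Global weak solutions in three dimensions for magnetoviscoelastic fluids and the full Ericksen–Leslie system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global weak solutions in three dimensions, for arbitrary finite-energy data, of the magnetoviscoelastic system and of the Ericksen–Leslie system with Leslie stress and arbitrary Frank constants. The constraint $|m|=1$ holds exactly and no defect measure appears. The elastic force is the integrable function $-(\nabla m)^Th$, where $h$ is the molecular field. We also construct global weak solutions of the three-dimensional Oseen–Frank gradient flow. The main tools are an $\varepsilon$-regularity theorem that uses neither minimality nor a monotonicity formula, and a capacity argument showing that a viscous fluid cannot sustain a force on the energy concentration set.

## 1. Results

### 1.1 The equations

Let $\Omega\subset\mathbb R^3$ be a bounded Lipschitz domain. We write $(\nabla u)_{ij}=\partial_ju_i$ and $(\operatorname{div}\sigma)_i=\partial_j\sigma_{ij}$. Consider

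$$
\begin{aligned}
\partial_tu+u\cdot\nabla u+\nabla p&=\operatorname{div}\big(A(m)\nabla u-B(m)^*h+FF^T\big)-(\nabla m)^Th,\quad \operatorname{div}u=0,\\
\partial_tF+u\cdot\nabla F&=(\nabla u)F+\kappa\Delta F,\\
\partial_tm+u\cdot\nabla m&=\alpha h-\beta\, m\times h+B(m)\nabla u,\quad |m|=1,
\end{aligned}\tag{1}
$$

where $h=(I-m\otimes m)\big(\operatorname{div}W_P(m,\nabla m)-W_y(m,\nabla m)\big)$. Here $\alpha,\kappa>0$ and $\beta\in\mathbb R$. The following coefficients depend smoothly on $y\in\mathbb S^2$:

- $W(y,\cdot)$ is a positive definite quadratic form on $\mathbb R^{3\times3}$.
- $A(y)$ is a linear map of $\mathbb R^{3\times3}$ with $A(y)\xi:\xi\ge c|\xi+\xi^T|^2$ for trace-free $\xi$, where $c>0$.
- $B(y):\mathbb R^{3\times3}\to y^\perp$ is linear.

On $\partial\Omega$ we impose $u=0$, $F=0$ and $m=m_0$, and we put $X=H^1_0(\Omega;\mathbb R^3)$. If $W=\frac12|P|^2$, we also allow the Neumann condition for $m$, and then $X=H^1(\Omega;\mathbb R^3)$.

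For $H^2$ maps,

$$(\nabla m)^Th=\operatorname{div}\big((\nabla m)^TW_P\big)-\nabla W.\tag{2}$$

Hence (1) contains the following two models.

**Magnetoviscoelastic fluids.** The system of Du, Shao and Simonett [DSS] is the case $W=\frac12|P|^2$, $A=\mu_s\mathrm{Id}$, $B=0$, with the Neumann condition.

**The full Ericksen–Leslie system.** Take $F=0$, $\beta=0$ and

$$2W=k_1(\operatorname{div}m)^2+k_2(m\cdot\operatorname{curl}m)^2+k_3|m\times\operatorname{curl}m|^2+k\big(\operatorname{tr}(\nabla m)^2-(\operatorname{div}m)^2\big),$$

with arbitrary $k_i>0$ and $k=\min k_i$. The last term is a null Lagrangian, so its coefficient is immaterial under Dirichlet conditions. Let $a_1,\dots,a_6$ be the Leslie coefficients, with $\gamma_1=a_3-a_2>0$ and Parodi's relation $\gamma_2=a_6-a_5=a_2+a_3$. Then $\alpha=1/\gamma_1$ and, with $D=\xi^{\rm sym}$,

$$
\begin{aligned}
A(y)\xi&=a_4D+\Big(a_1+\frac{\gamma_2^2}{\gamma_1}\Big)(y\cdot Dy)\,y\otimes y+\Big(a_5+a_6-\frac{\gamma_2^2}{\gamma_1}\Big)(Dy\otimes y)^{\rm sym},\\
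B(y)\xi&=\xi^{\rm skew}y-\frac{\gamma_2}{\gamma_1}(I-y\otimes y)Dy.
\end{aligned}
$$

Our assumption on $A$ is strict dissipativity.

**Definition.** A *global weak solution* of (1) consists of

$$u,F\in L^\infty_tL^2_x\cap L^2_tH^1_{0,x},\qquad m\in L^\infty_tH^1(\Omega;\mathbb S^2),\qquad h\in L^2_tL^2_x$$

on $\Omega\times(0,\infty)$, with $\operatorname{div}u=0$, $\partial_tm\in L^2_tL^{3/2}_x$ and $m(0)=m_0$, such that:

1. For a.e. $t$, we have $m-m_0\in X$, $h\cdot m=0$, and
$$\int h\cdot\phi=-\int\big(W_P:\nabla\phi+W_y\cdot\phi\big)\quad\text{for all }\phi\in X\cap L^\infty\text{ with }\phi\cdot m=0.\tag{3}$$
2. The third equation of (1) holds a.e. The first two, with their initial values, hold against test functions in $C_c^\infty(\Omega\times[0,\infty))$, solenoidal for the first.
3. With $E=\int\big(\frac12|u|^2+\frac12|F|^2+W\big)$, for a.e. $t$,
$$E(t)+\int_0^t\!\!\int\big(A(m)\nabla u:\nabla u+\kappa|\nabla F|^2+\alpha|h|^2\big)\le E(0).\tag{4}$$

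### 1.2 Previous work

For magnetoviscoelastic fluids, global weak solutions are known in two dimensions [BFLS, DKS]. In three dimensions, [DSS] gives local strong solutions, and global ones near constant equilibria. Later work, surveyed in [SS], concerns local solutions, small data, or relaxed problems.

For liquid crystals, global weak solutions are likewise known in two dimensions [LLW, HX]. The three-dimensional large-data results concern the simplified system, where $W=\frac12|P|^2$ and $B=0$. Lin and Wang [LW] treat initial directors with values in a hemisphere. Kortum and Wang [KW] treat axisymmetric data without swirl. For general data there are measure-valued solutions [La] and energy-variational solutions [LR]. For the full system, convergence of the Ginzburg–Landau approximation is known while a strong solution exists [FHM].

Without the fluid, global weak solutions are classical for $W=\frac12|P|^2$ [CS, AS]. For general Frank constants they were, to our knowledge, known only in two dimensions [HX, PWW]. Three-dimensional $\varepsilon$-regularity for anisotropic energies was known for minimizers [HKL, CL].

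### 1.3 New results

**Theorem 1.** For every $u_0\in L^2_\sigma(\Omega)$, $F_0\in L^2(\Omega)$ and $m_0\in H^1(\Omega;\mathbb S^2)$, system (1) has a global weak solution, with $F\equiv0$ if $F_0=0$. For a.e. $t$ there is a relatively closed set $\Sigma_t\subset\Omega$ such that
$$\mathcal H^1(\Sigma_t)\le CE(0),\qquad m(t)\in H^2_{\rm loc}(\Omega\setminus\Sigma_t).$$

**Theorem 2.** For every $m_0\in H^1(\Omega;\mathbb S^2)$, the equation $\partial_tm=\alpha h-\beta m\times h$ has a global weak solution, in the sense above with $u$, $F$ and their equations omitted. It has the partial regularity stated in Theorem 1. In particular, the three-dimensional Oseen–Frank gradient flow has global weak solutions for all $k_1,k_2,k_3>0$.

**Scope.** Theorem 1 writes the elastic force as the left side of (2), whereas [LW, KW] use the right side. For our solutions the two agree off $\Sigma_t$. We do not prove that they agree across $\Sigma_t$, so existence in the divergence formulation is not settled here. Identity (2) can fail even for weak limits of stationary harmonic maps [DLL]. This distinction does not arise in Theorem 2. In Section 6 we show that our formulation has the weak–strong uniqueness property for the system of [DSS].

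To state the regularity theorem, fix $K\ge1$. Let $\mathcal V$ be the class of smooth functions $V(y,P)$ on $\mathbb R^3\times\mathbb R^{3\times3}$ with $V(y,0)=0$, $V_P(y,0)=0$ and

$$K^{-1}\mathrm{Id}\le V_{PP}\le K\,\mathrm{Id},\qquad |V_{Py}|\le K|P|,\qquad P:V_P\le\tfrac52V.$$

In particular $|V_y|\le K|P|^2$. For $V\in\mathcal V$, $\varepsilon>0$ and an $\mathbb R^3$-valued map $m$, put

$$q=1-|m|^2,\qquad e=V(m,\nabla m)+\frac{q^2}{4\varepsilon^2},\qquad h=\operatorname{div}V_P-V_y+\varepsilon^{-2}qm.\tag{5}$$

**Theorem 3.** There are $\delta_1>0$ and $C$, depending only on $K$, with the following property. If $m\in H^2(B_r;\mathbb R^3)$ and
$$\delta:=\frac1r\int_{B_r}e+r\int_{B_r}|h|^2\le\delta_1,$$
then $r\int_{B_{r/8}}|\nabla^2m|^2\le C\delta$.

We borrow the use of good time slices from [LW] and the blow-up of defect measures from [Li]. Passing to the limit despite concentration is in the spirit of the concentration-cancellation method of DiPerna and Majda, which Kortum [Ko] applied to two-dimensional liquid crystals.

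## 2. An estimate under smallness at all scales

In Sections 2–4 we use the notation (5). For $m\in H^2$, the stress $S=eI-(\nabla m)^TV_P$ satisfies

$$\operatorname{div}S=-(\nabla m)^Th,\qquad \operatorname{tr}S\ge e/2,\qquad |S|\le Ce.\tag{6}$$

Put $\mu=\operatorname{tr}S\,dx$ and $\Theta(x,\rho)=\mu(B_\rho(x))/\rho$. Rescaling to $m(x_0+\ell\,\cdot)$ replaces $V$ by $\ell^2V(y,P/\ell)\in\mathcal V$ and $\varepsilon$ by $\varepsilon/\ell$. It preserves $\Theta$ and multiplies $\int|h|^2$ by $\ell$.

Call $B_\rho(x)$ *bad* if $\Theta(x,\rho)>\delta_0$, where $\delta_0=\delta_0(K)$ is fixed by the next lemma.

**Lemma 4.** If $\delta_0$ is small enough, $m\in H^2(B_r)$, and $B_r$ contains no bad ball, then
$$\int_{B_{r/2}}\big(|\nabla^2m|^2+\varepsilon^{-4}q^2\big)\le C\int_{B_r}\big(r^{-2}e+|h|^2\big).$$

*Proof.* Let $B=B_\rho(x)$ with $8B\subset B_r$, and put
$$H=\int_{8B}|\nabla^2m|^2,\qquad Y=\int_{8B}(\rho^{-2}e+|h|^2).$$
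Let $w=\zeta(m-\bar m)$, where $\bar m$ is the mean on $8B$ and $\zeta\in C_c^\infty(6B)$ is a standard cutoff equal to $1$ on $4B$. The hypothesis and $\|m-\bar m\|_{L^6(8B)}^2\le C\delta_0\rho$ give $\int_{B_s(z)}|\nabla w|^2\le C\delta_0s$ for all balls. Thus $\|w\|_{\rm BMO}^2\le C\delta_0$. The inequality $\|\nabla w\|_4^2\le C\|w\|_{\rm BMO}\|\nabla^2w\|_2$ (see [St]) yields

$$\int_{4B}|\nabla m|^4\le C\delta_0(H+Y).\tag{7}$$

We next show that

$$\varepsilon^{-4}\int_{2B}q^2\le C(H+Y).\tag{8}$$

This is immediate if $\varepsilon\ge\rho$, so assume $\varepsilon<\rho$. Where $|m|\ge\frac12$, equation (5) gives $\varepsilon^{-2}|q|\le C(|h|+|\nabla^2m|+|\nabla m|^2)$. For the remaining set, let $B'$ be a ball of radius $\varepsilon$ centred in $2B$. Since $\int_{B'}q^2\le C\delta_0\varepsilon^3$, we have $|m|\ge\frac34$ on at least half of $B'$. Poincaré's inequality for $(\frac34-|m|)_+$ gives
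$$|B'\cap\{|m|<\tfrac12\}|\le C\varepsilon^4\int_{B'}|\nabla m|^4.$$
Summing over a cover of bounded overlap and using (7) proves (8).

Now multiply the equation for $h$ by $\partial_k(\eta^2\partial_km)$, where $\eta$ is a cutoff between $B$ and $2B$. The Hessian of $\frac14(1-|y|^2)^2$ is at least $-(1-|y|^2)I$. Integration by parts and uniform convexity give
$$\int_B|\nabla^2m|^2\le C\int_{2B}\big(|\nabla m|^4+\varepsilon^{-2}|q||\nabla m|^2\big)+CY\le C\sqrt{\delta_0}\,H+CY.$$

Let $Q<\infty$ be the supremum of $\rho^2\int_{B_\rho(x)}|\nabla^2m|^2$ over balls with $B_{2\rho}(x)\subset B_r$. Covering $B_\rho(x)$ by boundedly many balls of radius $\rho/16$ gives
$$Q\le C\sqrt{\delta_0}\,Q+C\int_{B_r}(e+r^2|h|^2).$$
Absorb the first term, and then apply (8). ∎

## 3. Proof of Theorem 3

We use three standard facts.

- **Density.** If a Radon measure $\nu$ satisfies $\limsup_{s\to0}\nu(B_s(x))/2s\ge\theta$ on a Borel set $\Sigma$, then $\nu\ge\theta\,\mathcal H^1\llcorner\Sigma$ [AFP, Theorem 2.56].
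- **Slicing.** For a Borel set $\Sigma$ and a real 1-Lipschitz function $f$, we have $\int\#(\Sigma\cap\{f=s\})\,ds\le\mathcal H^1(\Sigma)$ [Fe, 2.10.25].
- **Capacity.** A compact subset of $\mathbb R^3$ with finite $\mathcal H^1$ measure has zero $H^1$-capacity [EG, §4.7].

### 3.1 Limits with vanishing energy

Let $U=B_1$ or $U=\mathbb R^3$. Consider $(V_n,\varepsilon_n,m_n)$, where $m_n$ is $H^2$ near any given compact subset of $U$ for large $n$. Suppose that $\delta_n\to0$, that the measures $\nu_n=\mu_n/\delta_n$ are locally bounded, and that $\delta_n^{-1/2}h_n\to0$ in $L^2_{\rm loc}(U)$.

Pass to a subsequence such that $S_n/\delta_n\rightharpoonup S_\infty$ as measures, and such that the sets $\{(x,\rho):B_\rho(x)\text{ is bad for }m_n\}$ converge in the sense of Kuratowski. Put $\nu=\operatorname{tr}S_\infty$, and let $\Sigma$ be the set of $x\in U$ for which $(x,0)$ lies in the limit set.

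The set $\Sigma$ is closed in $U$. Each of its points is, along the whole subsequence, a limit of centres of bad balls with radii tending to zero.

**Lemma 5.** Assume that $\liminf_{s\to0}\nu(B_s(x))/s\ge1$ for all $x\in\Sigma$. Then:

(a) $\nu\ge\frac12\mathcal H^1\llcorner\Sigma$, the measure $S_\infty\llcorner\Sigma$ is divergence free, and $\nu\llcorner\Sigma$ has support $\Sigma$.

(b) If $U=\mathbb R^3$ and $\nu(B_R)=O(R)$ as $R\to\infty$, then $\nu(\mathbb R^3\setminus\Sigma)=0$.

*Proof.* The first assertion is the density fact. In particular $\Sigma$ has locally finite length. By (6), $\operatorname{div}S_\infty=0$.

Let $\bar m_n$ be the mean of $m_n$ on $B_{1/2}$, and put $v_n=\delta_n^{-1/2}(m_n-\bar m_n)$. We may assume that $v_n\rightharpoonup v$ in $H^1_{\rm loc}(U)$. Bad balls inside a fixed compact set have radius $O(\delta_n)$. Hence a closed ball in $U\setminus\Sigma$ contains no bad ball for large $n$. By Lemma 4, locally in $U\setminus\Sigma$,
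$$v_n\to v\ \text{ uniformly and in }H^1,\qquad \varepsilon_n^{-2}q_n\to0\ \text{ in }L^2.$$

The maps $\Gamma_n(P)=\delta_n^{-1/2}(V_n)_P(\bar m_n,\delta_n^{1/2}P)$ vanish at $0$ and are uniformly Lipschitz and strongly monotone. We may assume that they converge locally uniformly to a map $\Gamma$ with the same properties. By (5) and the bounds on $V_{Py}$ and $V_y$,
$$\operatorname{div}\big(\Gamma(\nabla v)+o(1)\big)=g_n+o(1),\qquad g_n=-\delta_n^{-1/2}\varepsilon_n^{-2}q_nm_n.$$
The two errors tend to zero in $L^2_{\rm loc}(U\setminus\Sigma)$ and $L^1_{\rm loc}(U\setminus\Sigma)$, respectively.

Write $D_zf=f(\cdot+z)-f$. The elementary inequality
$$(|a|^2a-|b|^2b)\cdot(a-b)\ge\tfrac12(|a|^2+|b|^2)|a-b|^2$$
gives
$$D_zg_n\cdot D_zv_n\ge-\tfrac12\varepsilon_n^{-2}\big(q_n+q_n(\cdot+z)\big)|D_zv_n|^2.$$
Testing with $\theta D_zv_n$ and letting $n\to\infty$, we obtain

$$\int D_z\Gamma(\nabla v):\nabla(\theta D_zv)\le0\tag{9}$$

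for every $0\le\theta\in H^1\cap L^\infty$ with compact support in $(U\setminus\Sigma)\cap((U\setminus\Sigma)-z)$.

Fix $\zeta\in C_c^\infty(U)$ and a small $z$. By the capacity fact there are smooth $0\le\chi_i\le1$, equal to $1$ near $(\Sigma\cup(\Sigma-z))\cap\operatorname{supp}\zeta$, with $\chi_i\to0$ in $H^1$. Take
$$\theta=\zeta^2(1-\chi_i)\min(1,k/|D_zv|).$$
Letting $i\to\infty$ and then $k\to\infty$ gives (9) with $\theta=\zeta^2$. Hence $v\in H^2_{\rm loc}(U)$, and

$$\int\zeta^2|\nabla^2v|^2\le C\int|\nabla\zeta|^2|\nabla v|^2.\tag{10}$$

On $U\setminus\Sigma$ we have $S_\infty=pI-\Xi$, where $p$ is a scalar measure and $\Xi=(\nabla v)^T\Gamma(\nabla v)\in W^{1,1}_{\rm loc}(U)$. On that set $\nabla p=\operatorname{div}\Xi$. Almost every line parallel to an axis misses $\Sigma$, so $p$ extends to a function in $W^{1,1}_{\rm loc}(U)$.

Thus $S_\infty\llcorner(U\setminus\Sigma)$ is a $W^{1,1}_{\rm loc}$ field that is divergence free in all of $U$. It follows that $S_\infty\llcorner\Sigma$ is divergence free. Since $W^{1,1}_{\rm loc}\subset L^{3/2}_{\rm loc}$, we have $\nu(B_s(x)\setminus\Sigma)=o(s)$. This proves the statement about the support.

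In case (b), (10) gives $\int_{B_R}|\nabla^2v|^2=O(1/R)$. So $\nabla v$ and $p$ are constant, and the growth bound forces both to vanish. ∎

**Lemma 6.** Let $T$ be a divergence-free matrix measure on $U$ with $|T|\le C\tau$, where $\tau=\operatorname{tr}T$. Assume $0\in\operatorname{supp}\tau$. Consider either of the cases

- $U=B_1$, $f(x)=|x|$, $J=(0,1)$;
- $U=\mathbb R^3$, $f$ linear with $|\nabla f|=1$, $J=(0,\infty)$.

If $\tau(\{f<s\})<\infty$ for all $s\in J$, then $\operatorname{supp}\tau\cap\{f=s\}$ has at least two points for a.e. $s\in J$.

*Proof.* For a.e. $s$ we have $\tau(\{s\le f\le s+t\})=O(t)$ as $t\downarrow0$. Suppose that, for such an $s$, the slice is contained in $\{x_0\}$. Test $\operatorname{div}T=0$ with
$$(x-x_0)\,\zeta(x/R)\,\psi\big((f-s)/t\big).$$
Here $\zeta\in C_c^\infty$ equals $1$ on $B_1$, and $\psi$ is smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$.

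The term containing $\psi'$ tends to zero as $t\to0$, because $|x-x_0|\to0$ uniformly on the part of $\operatorname{supp}\tau$ that contributes to it. The gradient of $(x-x_0)\zeta(x/R)$ is bounded and tends to $I$ as $R\to\infty$. Hence $\tau(\{f\le s\})=0$. This contradicts $0\in\operatorname{supp}\tau$. ∎

### 3.2 Exclusion of bad balls

Theorem 3 follows from Lemma 4 and the next proposition.

**Proposition 7.** If $\delta_1$ is small enough, the hypotheses of Theorem 3 imply that $B_{r/4}$ contains no bad ball.

The idea is to blow up where the density around a bad ball is nearly least. This produces a strand of minimal mass per unit length. Before the limit, the bad balls along the strand have gaps. At a gap the strand must turn back, and that costs twice the available mass.

*Proof.* Scale to $r=4$. If the claim fails, there are $m_n\in H^2(B_4)$ with $\int_{B_4}(e_n+|h_n|^2)\to0$, each having a bad ball in $B_1$.

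**Step 1: choice of scale.** Call $(x,s)\in B_3\times(0,1]$ admissible if $B_\rho(x)$ is bad for some $\rho\le s$. Put
$$\Psi_n(x,s)=\frac{\Theta_n(x,s)+\sqrt s}{3-|x|}.$$
For fixed $n$, the radii of bad balls are bounded below, because $e_n\in L^3$. So the infimum of $\Psi_n$ over admissible pairs is positive. It tends to zero as $n\to\infty$, as one sees by using the given bad ball and any fixed small $s$.

Choose $(x_n,r_n)$ attaining the infimum up to a factor $1+1/n$, and put
$$\delta_n=\Theta_n(x_n,r_n)+\sqrt{r_n}.$$
Then $\delta_n\to0$, $r_n\le\delta_n^2$ and $r_n/(3-|x_n|)\to0$.

Rescale $B_{r_n}(x_n)$ to $B_1$, keeping the notation, and put $\nu_n=\mu_n/\delta_n$. Now $\nu_n(B_1)\le1$ and $\int|h_n|^2\le\delta_n^2$. Near-minimality gives

$$\nu_n(B_s(x))\ge s\big(1-o(1)-\sqrt s\big)\quad\text{if }x\in B_1,\ B_\rho(x)\text{ is bad, and }\rho\le s\le1.\tag{11}$$

Thus Lemma 5 applies in $B_1$. The bad ball centred at $0$ has radius $O(\delta_n)$, so $0\in\Sigma$. For Borel sets $G\subset B_1$, slicing gives

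$$\nu(G)\ge\frac12\int_0^1\#(\Sigma\cap G\cap\partial B_s)\,ds.\tag{12}$$

By Lemma 6, the right side is at least $1$ when $G=B_1$. Since $\nu(B_1)\le1$, equality holds in (12) for every $G$. Moreover $\Sigma\cap\partial B_s$ has exactly two points for a.e. $s$.

**Step 2: isolating one strand.** By countability, there are an open ball $D$ with $\overline{2D}\subset B_1\setminus\{0\}$ and a set $\mathcal A\subset(0,1)$ of positive measure with the following property. For $s\in\mathcal A$, one of the two points lies in $D$ and the other lies outside $\overline{2D}$.

Take a short closed interval $J$ centred at a density point of $\mathcal A$ that belongs to $\mathcal A$, and put $Q=\overline{2D}\cap\{|x|\in J\}$. Since $\Sigma$ is closed, we can arrange that
$$|\mathcal A\cap J|\ge0.99|J|,\qquad \Sigma\cap Q\subset D.$$
Equality in (12) gives $\nu(Q)\le0.505|J|$. Hence $\nu_n(Q)\le0.51|J|$ for large $n$.

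Let $\omega_n$ be the image of $\nu_n\llcorner Q$ under $x\mapsto|x|$, and define
$$d_n(t)=\inf\{t-|z|:\ B_\rho(z)\subset Q\text{ is bad for }m_n,\ |z|\le t\}.$$
We have $d_n(t)\to0$ whenever $t\in\operatorname{int}J$ is a limit from the left of points of $\mathcal A$. By Egorov's theorem, the convergence is uniform outside a subset of $J$ of measure at most $0.02|J|$.

The rising sun lemma gives, for $\theta>0$,
$$\Big|\Big\{t:\sup_{s>0}s^{-1}\omega_n((t-s,t))>\theta\Big\}\Big|\le0.51|J|/\theta,$$
and likewise for intervals to the right of $t$. Use $\theta=\frac34$ on the left and $\theta=51$ on the right. Since $0.68+0.01+0.02+0.2<1$, there are points $t_n$ in the middle four fifths of $J$ such that $d_n(t_n)\to0$ and

$$\omega_n((t_n-s,t_n))\le\tfrac34s,\qquad \omega_n((t_n,t_n+s))\le51s\qquad\text{for all }s>0.\tag{13}$$

**Step 3: blow-up at a gap.** If $B_\rho(z)\subset Q$ is bad and $\ell=t_n-|z|\ge0$, then (13) gives $\delta_0\rho\le52\delta_n(\ell+\rho)$. Hence $\rho\le C\delta_n\ell$. The radii are bounded below for fixed $n$, so $d_n(t_n)>0$.

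Choose such a ball, with centre $z_n$, for which $\ell_n=t_n-|z_n|\le2d_n(t_n)$. Along a subsequence $z_n\to z\in\Sigma\cap Q$, and $z$ is an interior point of $Q$. Put $b=z/|z|$ and rescale by $x=z_n+\ell_ny$. Locally uniformly in $y$,
$$\big(|z_n+\ell_ny|-|z_n|\big)/\ell_n\to y\cdot b.$$

By (11) and (13), both parts of Lemma 5 apply to the rescaled sequence on $\mathbb R^3$. Denote its limits by $S',\nu',\Sigma'$. Then $\nu'$ is concentrated on $\Sigma'$, and
$$0\in\Sigma',\qquad \Sigma'\cap\{\tfrac12<y\cdot b<1\}=\emptyset,\qquad \nu'(\{-s<y\cdot b<1\})\le\tfrac34(s+1).$$
These follow, in order, from $\rho\le C\delta_n\ell_n$, the choice of $z_n$, and (13).

Because of the gap, $S'\llcorner\{y\cdot b\le\frac12\}$ is divergence free. Apply Lemma 6 to it with $f(y)=-y\cdot b$. Together with slicing and $\nu'\ge\frac12\mathcal H^1\llcorner\Sigma'$, this gives
$$\nu'(\{-s<y\cdot b<0\})\ge s.$$
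Thus $s\le\frac34(s+1)$ for all $s>0$, which is false for $s=4$. ∎

## 4. Cutting off the concentration set

Write $\mathcal I f(x)=\int|f(y)||x-y|^{-2}dy$, and let $m^\lambda$ be the spatial mollification of $m$ at scale $\lambda$. In Lemmas 8 and 9 we assume
$$m\in H^2(B_4),\qquad \int_{B_4}(e+|h|^2)\le\Lambda,$$
and constants may depend on $K$ and $\Lambda$.

**Lemma 8.** There is $a=a(K)\in(0,\frac12]$ such that $\mu(\bigcup B_i)\le C(\sum r_i)^a$ for every finite family of balls $B_i$ meeting $B_1(0)$ whose radii satisfy $\sum r_i\le1$.

*Proof.* By (6) and the divergence theorem, for a suitable $a$ and a.e. $r$,
$$a\,\mu(B_r(x))\le r\int_{\partial B_r(x)}\operatorname{tr}S+r\int_{B_r(x)}|\operatorname{div}S|.$$
Use the ball construction of Jerrard [Je] and Sandier [Sa]. Whenever two closed balls meet, replace them by a ball that contains both and whose radius is the sum of their radii. Otherwise, dilate all balls about their centres by a common factor.

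Let $M(s)$ be the $\mu$-measure of the union when the total radius is $s\le1$. The balls stay in $\overline{B_3}$, and $M$ does not decrease at mergers. Between mergers, $sM'\ge aM-Cs$. Integrate $(s^{-a}M)'\ge-Cs^{-a}$ from $\sum r_i$ to $1$. ∎

The next cutoff varies slowly in a chosen direction $x_l$. This will let us correct it to a solenoidal field with a uniformly small error.

**Lemma 9.** There is $\gamma=\gamma(K)>0$ with the following property. Let $l\in\{1,2,3\}$, $N\ge N_0(K,\Lambda)$ and $\lambda=e^{-N}$. Then there is a Lipschitz function $\chi:\mathbb R^3\to[0,1]$ such that
$$|\operatorname{supp}\chi|\le CN\lambda^{1.94},\qquad \|\nabla\chi\|_2+\|\mathcal I(\partial_l\chi)\|_\infty\le CN^{-\gamma},$$
and
$$\|(1-\chi)\nabla(m^{\lambda'}-m^\lambda)\|_{L^2(B_1)}\le CN^{-\gamma}\qquad\text{for }0<\lambda'\le\lambda.\tag{14}$$

*Proof.* Put $r=N\lambda$, $R=\lambda^{0.97}$, $M=N^{1/4}$ and $L=N^{1/2}$. Define
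$$
\begin{aligned}
H&=\{x\in B_1:\Theta(x,s)>M\text{ for some }s\in[r,1]\},\\
Z&=\{x\in B_1\setminus H:B_r(x)\text{ contains a bad ball}\}.
\end{aligned}
$$

By Vitali's lemma, the $r$-neighbourhood of $H$ is covered by finitely many balls of total radius at most $C/M$. Lemma 8 gives
$$\|\nabla(m^{\lambda'}-m^\lambda)\|_{L^2(H)}\le CM^{-a/2}.$$

For $x\in B_1\setminus(H\cup Z)$, Lemma 4 gives
$$\int_{B_{r/4}(x)}|\nabla(m^{\lambda'}-m^\lambda)|^2\le C(\lambda/r)^2\int_{B_r(x)}(e+|h|^2).$$
Sum over a cover of bounded overlap. It follows that (14) holds, with $\gamma=a/8$, for any $\chi$ with values in $[0,1]$ that equals $1$ on $Z$. If $Z$ is empty, take $\chi=0$.

Otherwise, let $d$ be the distance to $Z$ in the norm $\big(L^{-2}x_l^2+\sum_{k\ne l}x_k^2\big)^{1/2}$. Then $|\nabla d|\le1$ and $|\partial_ld|\le1/L$. Put $Z_\rho=\{d\le\rho\}$. We claim that

$$|Z_\rho\cap B_s(y)|\le CML\rho^2s\qquad\text{for }4r\le\rho\le2R,\ s>0,\ y\in\mathbb R^3.\tag{15}$$

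Take a maximal $\rho$-separated set $\{x_i\}\subset Z$. Proposition 7 gives $\mu(B_\rho(x_i))\ge c\rho$. Since $x_i\notin H$, a ball of radius $s\ge\rho$ contains at most $CMs/\rho$ of the $x_i$.

The set $Z_\rho$ is covered by ellipsoids centred at the $x_i$ with semiaxes $3\rho,3\rho,3L\rho$. At most $CM(s+L\rho)/\rho$ of them meet $B_s(y)$, each in a set of volume at most $C\rho^2\min(s,L\rho)$. This proves (15).

Since $Z_\rho\subset B_2$, (15) implies
$$|Z_\rho|\le CML\rho^2,\qquad \mathcal I(\mathbf 1_{Z_\rho})\le C\sum_{s\in2^{\mathbb Z}}\min(s,ML\rho^2/s)\le C\rho\sqrt{ML}.$$

Now set
$$\chi=\min\Big(1,\frac{\log_+(R/d)}{\log(R/4r)}\Big).$$
The denominator is comparable to $N$. On each of the $O(N)$ dyadic shells $\{\rho/2\le d\le\rho\}$ between $4r$ and $R$,
$$|\nabla\chi|\le \frac{C}{N\rho},\qquad |\partial_l\chi|\le \frac{C}{NL\rho}.$$
Therefore $\|\nabla\chi\|_2^2\le CML/N=CN^{-1/4}$ and $\mathcal I(\partial_l\chi)\le C\sqrt{M/L}=CN^{-1/8}$. Finally $\operatorname{supp}\chi\subset Z_R$, which gives the bound on the support. ∎

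The concentration set may move rapidly in time. We handle this by freezing each frequency band on its own time scale.

**Proposition 10.** Let $V_n\in\mathcal V$ and $0<\varepsilon_n\le1$, and let $m_n(t)\in H^2(B_4)$ for a.e. $t\in(0,T)$. Suppose that $m_n\to m$ in $L^2(B_4\times(0,T))$ and that
$$\|e_n\|_{L^\infty_tL^1_x}+\|h_n\|_{L^2_tL^2_x}+\|\partial_tm_n\|_{L^2_tL^{3/2}_x}$$
is bounded. Then for each $l$ there are Lipschitz functions $\chi_n:\mathbb R^3\times(0,T)\to[0,1]$ such that

$$\operatorname*{ess\,sup}_t\Big(|\operatorname{supp}\chi_n(t)|+\|\nabla\chi_n\|_2+\|\mathcal I(\partial_l\chi_n)\|_\infty+\|\partial_t\chi_n\|_{6/5}\Big)\to0,\tag{16}$$

$$(1-\chi_n)\nabla m_n\to\nabla m\quad\text{strongly in }L^2(B_1\times(0,T)).\tag{17}$$

*Proof.* Fix a large $\Lambda$. Call $t$ good if $m_n(t)$ satisfies the hypotheses of Lemma 9. The other times have measure at most $C_0/\Lambda$, where $C_0$ denotes constants independent of $\Lambda$ and $n$. Put
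$$N_j=(21/20)^j,\qquad \lambda_j=e^{-N_j},\qquad \tau_j=\lambda_j^{8/5}.$$
Fix a large $J$. For each $n$ choose $J'>J$ with $\|\nabla(m_n-m_n^{\lambda_{J'}})\|_{L^2(B_1\times(0,T))}\le1/J$.

For $J\le j<J'$, divide time into intervals $I_{jk}$ of length $\tau_j$. If $I_{jk}$ contains a good time, choose one, call it $s_{jk}$, and let $\chi_{jk}$ be the cutoff of Lemma 9 for $m_n(s_{jk})$ and $N=N_j$. Otherwise put $\chi_{jk}=0$.

Let $0\le\theta_{jk}\le1$ equal $1$ on $I_{jk}$, vanish outside the tripled interval, and satisfy $|\theta_{jk}'|\le1/\tau_j$. Define
$$\chi=\min\Big(1,\sum_{j,k}\theta_{jk}(t)\chi_{jk}(x)\Big).$$
For each $t$ and $j$, only boundedly many $k$ contribute. Moreover
$$\tau_j^{-1}\|\chi_{jk}\|_{6/5}\le CN_j\lambda_j^{97/60-8/5}=CN_j\lambda_j^{1/60}.$$
Summing over $j\ge J$, the expression in (16) for $\chi$ is at most $C_\Lambda N_J^{-\gamma}$.

Let $D_j=\nabla(m_n^{\lambda_{j+1}}-m_n^{\lambda_j})$. For good $t\in I_{jk}$, (14) gives
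$$\|(1-\chi(t))D_j(t)\|_{L^2(B_1)}\le CN_j^{-\gamma}+C\lambda_{j+1}^{-1}\|m_n(t)-m_n(s_{jk})\|_2.$$
The energy bounds $m_n$ in $L^\infty_tL^6_x$. Interpolation between $L^{3/2}$ and $L^6$ yields
$$\|m_n(t)-m_n(s_{jk})\|_2^2\le C\Big(\int_{I_{jk}}\|\partial_tm_n\|_{3/2}\Big)^{4/3}\le C\tau_j^{1/3}\int_{I_{jk}}\|\partial_tm_n\|_{3/2}^{4/3}.$$
Integrate in $t$ and sum over $k$. The $L^2$ norm of $(1-\chi)D_j$ over the good times is at most
$$CN_j^{-\gamma}+C\lambda_{j+1}^{-1}\tau_j^{2/3}=CN_j^{-\gamma}+C\lambda_j^{1/60}.$$
Sum over $j$, and use the energy bound at the remaining times. This gives
$$\|(1-\chi)\nabla(m_n-m_n^{\lambda_J})\|_{L^2(B_1\times(0,T))}\le C_\Lambda N_J^{-\gamma}+1/J+C_0\Lambda^{-1/2}.$$

For fixed $J$, we have $\nabla m_n^{\lambda_J}\to\nabla m^{\lambda_J}$ in $L^2$. As $J\to\infty$, we have $\nabla m^{\lambda_J}\to\nabla m$, and $\|\chi\nabla m\|_2\to0$ uniformly in $n$. Thus the errors in (16) and (17) become arbitrarily small if we choose first $\Lambda$, then $J$, and then $n$ large. A diagonal choice completes the proof. ∎

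## 5. Proof of Theorems 1 and 2

### 5.1 Approximate solutions

Extend $A$, $B$ and the coefficients of $W$ smoothly to $y\in\mathbb R^3$. Make the extensions constant outside a compact set, preserve the coercivity conditions, and extend constant coefficients by constants.

Choose a smooth compactly supported $\psi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$, with $s|\psi'|+s^2|\psi''|$ uniformly small. A slowly varying function of $\log s$ has these properties. Put
$$W_\varepsilon(y,P)=\tfrac12|P|^2+\psi(\varepsilon|P|)\big(W(y,P)-\tfrac12|P|^2\big).$$
Up to a small error, its Hessian in $P$ is a convex combination of $\mathrm{Id}$ and $W_{PP}$. Likewise $P:(W_\varepsilon)_P-2W_\varepsilon$ is a small multiple of $|P|^2$. Hence $W_\varepsilon\in\mathcal V$, with $K$ independent of $\varepsilon$. For fixed $\varepsilon$, both $(W_\varepsilon)_y$ and $(W_\varepsilon)_{Py}$ are bounded.

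Let $\Pi(y)$ be smooth, compactly supported, parallel to $y$, and equal to $y$ for $|y|\le2$. The approximate system is (1) with three changes:

- The constraint $|m|=1$ is dropped.
- The field $h$ is given by (5) with $V=W_\varepsilon$.
- The term $m\times h$ is replaced by $\Pi(m)\times h$.

With $\mathcal E_\varepsilon(m)=\int e$, the definition of $h$ and the boundary condition mean that $m-m_0\in X$ and

$$\int h\cdot\phi=-D\mathcal E_\varepsilon(m)[\phi]\qquad\text{for all }\phi\in X.\tag{18}$$

We solve this system by Galerkin's method. For $u$ and $F$, use sequences that are $C^1$-dense in the solenoidal and the matrix-valued $C_c^\infty$ fields, respectively. Let $X_k\subset X$ be spanned by the first $k$ eigenfunctions of the Laplacian with form domain $X$. Its $L^2$ projection $P_k$ converges strongly to the identity in $X$. Seek $m_k\in m_0+X_k$ with $m_k(0)=m_0$, and define $h_k\in X_k$ by (18) for $\phi\in X_k$.

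Testing the projected equations with $u_k$, $F_k$ and $-h_k$ cancels all coupling terms. This gives (4) as an identity, with $\mathcal E_\varepsilon$ in place of $\int W$. With Korn's inequality, we obtain global Galerkin solutions and uniform energy bounds. If $F_0=0$, then $F_k\equiv0$.

The force is bounded in $L^2_tL^1_x$, so the pairings of $u_k$ and $F_k$ with each basis element are equicontinuous in time. With the $L^2_tH^1_x$ bounds, this gives strong convergence of a subsequence in $L^2(\Omega\times(0,T))$ for every $T$. Also $\partial_tm_k$ is bounded in $L^2_tX^*$, since $u_k\cdot\nabla m_k$ is bounded in $L^2_tL^{3/2}_x$. Hence $m_k\to m$ in $C([0,T];L^2)$.

Use $\phi=m_k-m_0-P_k(m-m_0)$ in the projected form of (18). The terms $h_k$, $(W_\varepsilon)_y$ and $\varepsilon^{-2}q_km_k$ are bounded in $L^2$, so
$$\int_0^T\!\!\int(W_\varepsilon)_P(m_k,\nabla m_k):\nabla(m_k-m)\to0.$$
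Uniform convexity gives $m_k\to m$ in $L^2(0,T;H^1)$, and every term passes to the limit.

We obtain a global solution $(u_\varepsilon,F_\varepsilon,m_\varepsilon,h_\varepsilon)$ satisfying the energy inequality. For a.e. $t$, we have $\operatorname{div}(W_\varepsilon)_P\in L^2$. Since $(W_\varepsilon)_{Py}$ is bounded, difference quotients give $m_\varepsilon(t)\in H^2_{\rm loc}(\Omega)$.

### 5.2 The limit

We have $\mathcal E_\varepsilon(m_0)\to\int W(m_0,\nabla m_0)$. So the energy bounds, and the bound on $\partial_tm_\varepsilon$ in $L^2_tL^{3/2}_x$, are uniform in $\varepsilon$. Along a sequence $\varepsilon_n\to0$ we have weak convergence in the energy spaces. As above, on bounded time intervals,
$$(u_n,F_n)\to(u,F)\ \text{ in }L^2_tL^2_x,\qquad m_n\to m\ \text{ in }C_tL^2_x,\qquad h_n\rightharpoonup h\ \text{ in }L^2_tL^2_x.$$

The penalty term forces $|m|=1$. The second and third equations of (1) pass to the limit. Multiplying the third by $m$ gives $h\cdot m=0$. Inequality (4) follows by lower semicontinuity.

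It remains to prove (3), to identify the limit of the force $f_n=(\nabla m_n)^Th_n$, and to prove partial regularity. For the interior statements we use a partition of unity and work in a ball $B_\rho(x)$ with $B_{4\rho}(x)\Subset\Omega$. Proposition 10 applies there after a spatial dilation. To simplify notation, we write these balls as $B_1$ and $B_4$.

**The molecular field.** For $\xi\in C_c^\infty(B_1\times(0,T);\mathbb R^3)$, test (18) with
$$\phi_n=(1-\chi_n)^2\,\Pi(m_n)\times\xi.$$
The penalty term vanishes, because $\phi_n\cdot m_n=0$. The term containing $\nabla\chi_n$ tends to zero by (16).

By (16) and (17), $\nabla m_n\to\nabla m$ in measure. The remaining integrands on the right of (18) therefore converge in measure. They are bounded by $C(1+|(1-\chi_n)\nabla m_n|^2)$, which converges in $L^1$. Hence (3) holds for $\phi=m\times\xi$.

In the Neumann case, test instead with $m_n\times\xi$, where $\xi$ is smooth up to the boundary. This gives
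$$\int h_n\cdot(m_n\times\xi)=-\int\partial_km_n\cdot(m_n\times\partial_k\xi),$$
which passes to the limit directly.

In both cases, every $\phi$ allowed in (3) equals $m\times(\phi\times m)$. Approximating $\phi\times m$ boundedly and in $X$ proves (3).

**The force.** Fix $l$ and a scalar $\varphi\in C_c^\infty(B_1\times(0,T))$, and put $w_n=\varphi\chi_n\mathbf e_l$. By (17),
$$\iint\varphi\,(f_n)_l-\iint f_n\cdot w_n=\iint\varphi\,h_n\cdot(1-\chi_n)\partial_lm_n\to\iint\varphi\,h\cdot\partial_lm.$$
So it suffices to show that $\iint f_n\cdot w_n\to0$.

Take $\zeta\in C_c^\infty(B_3)$ with $\zeta=1$ on $B_2$, and define the solenoidal field
$$
\begin{aligned}
v_n&=\operatorname{curl}\big(\zeta\operatorname{curl}(-\Delta)^{-1}w_n\big)\\
&=w_n+\zeta\nabla(-\Delta)^{-1}\partial_l(\varphi\chi_n)+\nabla\zeta\times\operatorname{curl}(-\Delta)^{-1}w_n.
\end{aligned}
$$
Since $\mathcal I\chi_n\le C|\operatorname{supp}\chi_n(t)|^{1/3}$, (16) gives
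$$\|v_n-w_n\|_\infty\le C\|\mathcal I(\partial_l\chi_n)\|_\infty+C\|\mathcal I\chi_n\|_\infty\to0.$$
The Calderón–Zygmund estimates and (16) also give
$$\|\nabla v_n\|_{L^\infty_tL^2_x}+\|\partial_tv_n\|_{L^\infty_tL^{6/5}_x}\to0.$$

The field $v_n$ is bounded and has compact support. By mollification it is admissible in the approximate momentum equation, so
$$\iint f_n\cdot v_n=\iint u_n\cdot\partial_tv_n+\iint\big(u_n\otimes u_n-A(m_n)\nabla u_n+B(m_n)^*h_n-F_nF_n^T\big):\nabla v_n.$$
Here $u_n$ is bounded in $L^2_tL^6_x$, and the bracket is bounded in $L^1(0,T;L^2)$. The right side therefore tends to zero. Since $f_n$ is bounded in $L^1(\Omega\times(0,T))$, we conclude that $\iint f_n\cdot w_n\to0$.

Thus $f_n\to(\nabla m)^Th$ in distributions. The bound in $L^2_tL^1_x$ extends this convergence to test functions that do not vanish at $t=0$. The momentum equation follows.

**Partial regularity.** By Fatou's lemma, for a.e. $t$ there is a subsequence along which $\|h_n(t)\|_2$ is bounded and $e_n(t)\,dx\rightharpoonup\sigma_t$, with $\sigma_t(\Omega)\le E(0)$.

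Let $\Sigma_t$ be the set of points having no neighbourhood on which $m(t)\in H^2$. By Theorem 3, $\sigma_t(\overline{B_r(x)})\ge\delta_1r/2$ for every $x\in\Sigma_t$ and all small $r$. The density fact gives $\mathcal H^1(\Sigma_t)\le4E(0)/\delta_1$. This proves Theorem 1.

For Theorem 2, omit $u$, $F$ and the step concerning the force. ∎

## 6. Weak–strong uniqueness

**Proposition 11.** Consider the system of [DSS] on a smooth bounded domain. If $(U,G,n)\in C^3(\overline\Omega\times[0,T])$ is a classical solution, then every weak solution with the same data agrees with it on $[0,T]$.

*Proof.* Put $k=\Delta n+|\nabla n|^2n$ and
$$v=u-U,\qquad H=F-G,\qquad w=m-n,\qquad g=h-k.$$
The field $U$ is admissible in the momentum equation. Indeed, it can be approximated by compactly supported solenoidal fields in $W^{1,4}$, and hence uniformly. Also, (3) gives
$$-\frac d{dt}\int\nabla m:\nabla n=\int\partial_tm\cdot\Delta n+\int(h-|\nabla m|^2m)\cdot\partial_tn.$$

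Add (4) to the energy identity of the classical solution, and subtract the cross terms $\int(u\cdot U+F:G+\nabla m:\nabla n)$. Using $m\cdot\partial_tm=n\cdot\partial_tn=0$, we obtain
$$\frac12\int\big(|v|^2+|H|^2+|\nabla w|^2\big)(t)+\int_0^t\!\!\int\big(\mu_s|\nabla v|^2+\kappa|\nabla H|^2+\alpha|g|^2\big)\le\int_0^t\!\!\int\mathcal R,$$
where
$$
\begin{aligned}
\mathcal R={}&-(v\cdot\nabla U)\cdot v-(v\cdot\nabla G):H+\nabla U:HH^T-\nabla v:GH^T\\
&+(U\cdot\nabla w)\cdot g-(v\cdot\nabla w)\cdot k-\beta\,w\cdot(g\times k)\\
&+|\nabla n|^2w\cdot\partial_tw-(|\nabla m|^2-|\nabla n|^2)\,w\cdot\partial_tn.
\end{aligned}
$$
Moreover $|w|\le2$ and
$$\partial_tw=-v\cdot\nabla n-u\cdot\nabla w+\alpha g-\beta(m\times g+w\times k).$$
Hence
$$|\mathcal R|+|w\cdot\partial_tw|\le\tfrac{\mu_s}2|\nabla v|^2+\tfrac\alpha2|g|^2+C\big(|v|^2+|H|^2+|w|^2+|\nabla w|^2\big).$$
Add the identity $\frac12\int|w(t)|^2=\int_0^t\!\int w\cdot\partial_tw$ and apply Gronwall's lemma. ∎
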